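# Hirzebruch–Zagier cycles modulo $p$ and twisted adjoint $L$-values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a Hilbert newform of weight two over a totally real field $F$, and let $E/F$ be a quadratic extension. Under a parity condition on the signature of $E$, we prove that the Hecke translates of one Hirzebruch–Zagier cycle form the whole lattice of base change classes on a quaternionic locally symmetric space over $E$. For $E$ totally real, we deduce the $p$-part of the Bloch–Kato formula for the ratio $L(1,\mathrm{Ad}f\otimes\eta_{E/F})/L(1,\mathrm{Ad}f)$, over every $F$. For $F$ of even degree and $E$ totally real or CM, we obtain the period relation and the congruence formula predicted by Hida and by Doi, Hida and Ishii, in terms of canonical periods. The level is arbitrary away from $p$, and $f$ need not be ordinary.

## 1. Introduction

The adjoint $L$-value of a modular form measures its congruences with other forms. Doi, Hida and Ishii [DHI] observed that its twist by the character of a quadratic extension $E/F$ appears to measure congruences of another kind: those between the base change to $E$ and forms which do not come from $F$. Hida [Hi] expressed the twisted value as a period along a Hirzebruch–Zagier cycle, and conjectured an exact formula together with an integral relation between periods over $F$ and over $E$. Cauchi, Nicole and Rosso [CNR] interpolate these cycles and values for an arbitrary totally real $F$, and recall both conjectures.

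Since the cycle is integral, it gives a divisibility. Equality requires that its base change component, suitably normalised, be non-zero modulo $p$. We prove this non-vanishing.

### 1.1. Main results

Let $F$ be totally real of degree $d$, and let $f$ be a Hilbert newform over $F$ of parallel weight two and trivial character. For instance, $f$ may come from a modular elliptic curve. Let $E/F$ be any quadratic extension, with character $\eta$, and let $f_E$ be the base change. Write $R$ for the set of real places of $F$ which split in $E$, and put $a=|R|$ and $b=d-a$.

Fix a prime $p$, an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$, and a large finite extension $\mathcal O$ of $\mathbb Z_p$, with uniformiser $\varpi$ and valuation $\mathrm{ord}(\varpi)=1$. We write $x\doteq y$ when $x/y$ is a $p$-adic unit. Let $\rho_f$ be the Galois representation of $f$ and $\bar\rho$ its reduction. Throughout we assume:

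**(H)** The prime $p\ge7$ is unramified in $E$ and prime to the level of $f$, and the image of $\bar\rho$ is not solvable.

Let $\Sigma$ be a finite set of primes of $F$, none above $p$, containing those where $f$ or $E/F$ ramifies. The symbol $L^\Sigma$ omits the factors at $\Sigma$ and at infinity. Set

$$r(f)=\frac{L^\Sigma(1,\mathrm{Ad}f\otimes\eta)}{L^\Sigma(1,\mathrm{Ad}f)}.$$

For $\chi\in\{1,\eta\}$, let $\mathrm{Sel}_\Sigma(\chi)\subset H^1(F,\mathrm{ad}^0\rho_f\otimes\chi\otimes\mathbb Q_p/\mathbb Z_p)$ consist of the classes which satisfy the Bloch–Kato local conditions outside $\Sigma$.

**Theorem 1.1.** *If $E$ is totally real, then*

$$\mathrm{ord}\,r(f)=\mathrm{length}_{\mathcal O}\,\mathrm{Sel}_\Sigma(\eta)-\mathrm{length}_{\mathcal O}\,\mathrm{Sel}_\Sigma(1).$$

This is the quotient of the conjectural Bloch–Kato formulas for $\mathrm{Ad}f\otimes\eta$ and $\mathrm{Ad}f$, in which the motivic periods cancel. The theorem can be iterated. It therefore carries the formula of [DFG] for a form over $\mathbb Q$ to every totally real tower of quadratic extensions in which $p$ is unramified.

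Theorem 1.1 follows from a geometric statement which allows $E$ to have complex places. Let $\mathbb T$ be the local Hecke algebra of $\bar\rho$ at level $\Sigma$, and $c(f)$ the congruence number of $f$ in it (§2.3). Suppose that $a$ is even, and let $B/F$ be the quaternion algebra ramified exactly at $R$. The locally symmetric space $Y$ of $B\otimes_FE$ has dimension $3b$. Let $\mathcal H$ be the $\bar\rho$-part of $H^b(Y,\mathcal O)$ modulo torsion, and $z\in\mathcal H$ the Hirzebruch–Zagier class (§3.1). For a cuspidal class $\omega$, represented by a harmonic form, put $\|\omega\|^2=\int_Y\omega\wedge *\omega$. This expression is quadratic in $\omega$ and involves no complex conjugation.

We call $\Sigma$ *admissible* if $a=0$, or if $\Sigma$ contains two primes split in $E$ at which $\bar\rho$ is unramified with Frobenius eigenvalues $1,-1$. Every $\Sigma$ lies in an admissible set: apply Chebotarev's theorem to a complex conjugation at a place of $R$.

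**Theorem 1.2.** *Suppose that $a$ and $b$ are even and that $\Sigma$ is admissible.*

1. *The map $t\mapsto tz$ is an isomorphism from $\mathbb T$ onto the sublattice of $\mathcal H$ formed by the classes all of whose eigencomponents are base changes from $F$.*
2. *A generator $\delta$ of the $f_E$-eigenline of $\mathcal H$ satisfies $\|\delta\|^2\doteq\pi^b\,c(f)^2\,r(f)$.*

The canonical period of $f$ at level $\Sigma$ is

$$\Omega(f)=\frac{L^\Sigma(1,\mathrm{Ad}f)}{\pi^d\,c(f)}.$$

When $E$ is CM, let $\Omega_1(f_E)$ and $\Omega_2(f_E)$ be the Betti periods of $f_E$ at level $\Sigma$ in degrees $d$ and $2d$, and let $c(f_E)$ be its congruence number in $\mathcal H$ (§5.3).

**Corollary 1.3.** *Suppose that $d$ is even.*

1. *If $E$ is totally real, then*
$$\Omega(f_E)\doteq\Omega(f)^2,\qquad \frac{c(f_E)}{c(f)}\doteq\frac{L^\Sigma(1,\mathrm{Ad}f\otimes\eta)}{\pi^d\,\Omega(f)}.$$
2. *If $E$ is CM, then*
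$$\Omega_1(f_E)\doteq\Omega(f),\qquad \frac{c(f_E)}{c(f)}\doteq\frac{L^\Sigma(1,\mathrm{Ad}f\otimes\eta)}{\Omega_2(f_E)}.$$

In both cases $c(f_E)/c(f)$ is the congruence number between $f_E$ and the forms which are not base changes; see [TU, §2]. In (2) the $L$-value is not critical.

These results do not settle the conjectures in full. We treat weight two only, with imprimitive forms and canonical periods. Replacing a canonical period by Betti periods of a Hilbert modular variety requires a multiplicity one theorem for its middle cohomology, such as that of [Dim], and we prove no new case of this. We also leave aside the $\Lambda$-adic generating series proposed in [CNR].

### 1.2. Relation to previous literature

Tilouine and Urban [TU] treat $F=\mathbb Q$ in even weight. They impose a ramification hypothesis on $\bar\rho$, minimality of the level for the Selmer formula, and a sign condition when $E$ is imaginary. The idea of playing Hida's linear form against the theorems of Cornut and Vatsal is theirs. Lv and Xie [LX] compare canonical periods for totally real quadratic extensions of a general $F$, by way of the anticyclotomic main conjecture in its ordinary form. No main conjecture is used here. For $\mathrm{GL}_3$, Ricoul [Ri] proves one divisibility.

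Section 3 uses a simple case of the trace formula of Jacquet and Lai [JL]. The Galois averaging in Section 4 follows Vatsal [Va].

Two observations allow us to reach every level and mixed signatures. First, if the Euler factors at $\Sigma$ are removed from the forms and the cycles are suitably translated, all bad local integrals become $p$-adic units. Second, $\mathbb T$ is Gorenstein, so the required non-vanishing can be checked on any form congruent to $f$. We check it on a form with supercuspidal components.

### 1.3. Structure of the manuscript

Section 2 contains the local calculations and the facts needed about Hecke algebras. Section 3 computes the Hirzebruch–Zagier period. Section 4 constructs toric cycles whose periods we can control modulo $p$. In Section 5 we pair the two kinds of cycles and prove the theorems.

## 2. Preliminaries on test vectors and Hecke algebras

### 2.1. Measures

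Let $M$ denote $F$ or $E$. We also write $\Sigma$ for the primes of $M$ above $\Sigma$, and $q_v$, $\mathcal O_v$, $\varpi_v$ have their usual meanings.

Let $\psi_F$ be the standard additive character, and put $\psi_E(x)=\psi_F(\mathrm{Tr}\,\theta x)$, where $\theta\in E^\times$ has trace zero and is a unit above $p$. Then $\psi_E$ is trivial on $\mathbb A_F$. Its conductor comes from an ideal of $F$, because the relative different is locally generated by an element of trace zero. We write the formulas for unramified additive characters. At the finitely many other primes, none above $p$, one translates by an element of $F_v^\times$, and this only introduces powers of $q_v^{1/2}$.

Global measures are Tamagawa measures, and local measures are derived from self-dual additive measures. We use the following standard volumes.

* For $v\nmid p$, an open pro-$q_v$ subgroup has volume $\doteq1$. The groups $\mathcal O_v^\times$ and $\Gamma_0(v^n)\subset\mathrm{PGL}_2(M_v)$, $n\ge1$, have volume $\doteq1-q_v^{-1}$.
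* Outside a large finite set $S$, the product of the hyperspecial subgroups has volume $\zeta_M^S(2)^{-1}$ for a form of $\mathrm{PGL}_2$. It has volume $L^S(1,\varepsilon)^{-1}$ for the torus attached to a quadratic character $\varepsilon$.
* The compact form of $\mathrm{PGL}_2(\mathbb R)$ has volume $\doteq\pi^2$, and $\mathbb C^\times/\mathbb R^\times$ has volume $\doteq\pi$. Up to units, the measures on $\mathrm{PGL}_2(\mathbb R)$ and $\mathrm{PGL}_2(\mathbb C)$ push forward to $\pi$ and $\pi^2$ times hyperbolic measure, respectively.

### 2.2. Depleted vectors

Let $v\nmid p$, and let $\sigma_v$ be a generic unitary representation of $\mathrm{PGL}_2(M_v)$ in its Kirillov model. The matrix $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ multiplies $W(t)$ by $\psi(xt)$. The invariant bilinear form is

$$\beta_v(W,W')=\int_{M_v^\times}W(t)W'(-t)\,\frac{dt}{|t|}.$$

The *depleted vector* $W^\circ$ is the characteristic function of $\mathcal O_v^\times$. Let $m$ be the degree of the Euler polynomial of $\sigma_v$, and let $n$ be the sum of $m$ and the conductor exponent. Let $\mathsf w$ be the Atkin–Lehner involution of level $v^n$.

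**Lemma 2.1.**

1. *The vector $W^\circ$ spans the generalised kernel of $U_v$ on the $\Gamma_0(v^n)$-invariants. The other eigenvalues of $U_v$ are the inverse roots of the Euler polynomial.*
2. *We have $\beta_v(W^\circ,W^\circ)\doteq\beta_v(W^\circ,\mathsf wW^\circ)\doteq\mathrm{vol}\,\Gamma_0(v^n)$.*
3. *Let $\chi$ be a finite order character of conductor exponent $e$. If $t\mapsto\psi(xt)$ has conductor exponent $\max(1,e)$, then $\int (n(x)W^\circ)(t)\chi(t)\,dt/|t|\doteq1$. The same holds when the depleted vector of $E\otimes F_v$ is integrated over $F_v^\times$, the conductors then being taken over $F_v$.*

*Proof.* The invariants have the basis $W_i=\mathrm{diag}(\varpi_v^{-i},1)W^{\rm new}$, $0\le i\le m$, and (1) is the usual description of $U_v$ on oldforms.

We have $W^\circ=\sum b_iW_i$, where the $b_i$ are the coefficients of the Euler polynomial, up to powers of $q_v^{1/2}$. Since the central character is trivial, $b_m$ is $\pm$ a power of $q_v^{1/2}$. As $\mathsf wW_i=\pm W_{m-i}$, the function $\mathsf wW^\circ$ equals $\pm b_m$ on $\mathcal O_v^\times$. This proves (2).

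The integral in (3) is $\int_{\mathcal O_v^\times}\psi(xt)\chi(t)\,dt$. It is a power of $q_v^{1/2}$ times either $-1$ or a primitive Gauss sum, and such a sum divides a power of $q_v$. ∎

### 2.3. Hecke algebras

For $v\in\Sigma$ put $n_v=2+\mathrm{Swan}_v(\bar\rho|_{G_M})$. Let $\mathcal U_M\subset\mathrm{PGL}_2(\mathbb A_{M,f})$ be $\Gamma_0(v^{n_v})$ at $\Sigma$ and $\mathrm{PGL}_2(\mathcal O_v)$ elsewhere. From now on $\mathsf w$ denotes the product of the local involutions.

Let $\mathbf T_M$ be the polynomial $\mathcal O$-algebra on the $T_v$ for $v\notin\Sigma$, $v\nmid p$, and the $U_v$ for $v\in\Sigma$. Let $\mathfrak m$ be its maximal ideal which is attached to $\bar\rho|_{G_M}$ and contains the $U_v$.

Let $\mathcal P$ be the set of weight two newforms $g$ over $F$, with trivial character and unramified outside $\Sigma$, such that $\bar\rho_g\simeq\bar\rho$. Swan conductors depend only on the residual representation. By local-global compatibility, the integer $n$ of §2.2 is therefore $n_v$, for $g$ and for $g_E$. The non-zero eigenvalues of $U_v$ are units, so the $\mathfrak m$-part of the $\mathcal U_M$-invariants is the line of the vector which is depleted at $\Sigma$ and spherical elsewhere.

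The set $\mathcal P$ is finite. We let $\mathbb T\subset\prod_{g\in\mathcal P}\mathcal O$ be the image of $\mathbf T_F$. Let $t_g$ generate the intersection of $\mathbb T$ with the factor indexed by $g$. Its $g$-coordinate is the congruence number $c(g)$.

For $d$ even, let $D/F$ be the totally definite quaternion algebra unramified at all finite places. Let $\mathcal M$ be the localisation at $\mathfrak m$ of the module of $\mathcal O$-valued functions on $\mathrm PD^\times(F)\backslash\mathrm PD^\times(\mathbb A_{F,f})/\mathcal U_F$.

**Theorem 2.2** (Fujiwara [Fu]). *Suppose that $d$ is even. Then $\mathbb T$ is the universal ring for deformations of $\bar\rho$ with cyclotomic determinant which are flat above $p$ and unramified outside $\Sigma$ and $p$. It is a complete intersection, and $\mathcal M$ is free of rank one over it. In particular, $\mathrm{ord}\,c(f)=\mathrm{length}\,\mathrm{Sel}_\Sigma(1)$.*

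These are the $R=T$ and freeness theorems of [Fu], with the determinant fixed. The minimal modular lift they require exists by [Gee, §3.1]. We omit the auxiliary prime used there to make the level neat. Indeed $\zeta_p+\zeta_p^{-1}\notin E$, so all finite stabilisers in this paper have order prime to $p$.

Let $\varphi_g$ generate the $g$-eigenline of $\mathcal M$. Write $(\varphi,\varphi')=\sum_x\varphi(x)\varphi'(x)/|\mathrm{Stab}(x)|$ and $\|\varphi\|^2=(\varphi,\varphi)$. The pairing $(\varphi,\mathsf w\varphi')$ on $\mathcal M$ is perfect and $\mathbb T$-equivariant. Freeness and Lemma 2.1(2) give

$$\|\varphi_g\|^2\doteq c(g).\tag{2.1}$$

**Lemma 2.3.** *Let $\Phi\neq0$ be a smooth $\overline{\mathbb F}_p$-valued automorphic form on $\mathrm PD^\times$ whose eigenvalues for almost all $T_v$ are those of a twist of $\bar\rho$. If $\Phi$ is fixed by $\mathrm{PGL}_2(\mathcal O_v)$, then it is not fixed by $n(\varpi_v^{-1}\mathcal O_v)$.*

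*Proof.* Otherwise $\Phi$ is fixed by $\mathrm{SL}_2(F_v)$. By strong approximation it factors through the reduced norm, which contradicts the irreducibility of $\bar\rho$. ∎

**Lemma 2.4.** *Let $E$ be totally real, with $d$ arbitrary. For $\chi\in\{1,\eta\}$, the number*

$$\Delta(\chi)=\mathrm{length}\,\mathrm{Sel}_\Sigma(\chi)-\mathrm{ord}\,L^\Sigma(1,\mathrm{Ad}f\otimes\chi)$$

*is finite and independent of $\Sigma$.*

*Proof.* Theorem 2.2 applies over $E$, where the Selmer group is $\mathrm{Sel}_\Sigma(1)\oplus\mathrm{Sel}_\Sigma(\eta)$. Hence

$$\Delta(1)+\Delta(\eta)=\mathrm{ord}\,c(f_E)-\mathrm{ord}\,L^\Sigma(1,\mathrm{Ad}f_E).$$

At a new prime $v$ of $E$, depletion is the identity minus the average over $n(\varpi_v^{-1}\mathcal O_v)$. By Lemma 2.3 it takes a primitive eigenfunction to a primitive one. The ratio of $\beta_v(W,W)$ to the volume of the level is $L_v(1,\mathrm{Ad})$ for the spherical vector, and a unit for $W^\circ$. By (2.1), $c(f_E)$ is multiplied by $L_v(1,\mathrm{Ad})^{-1}$ up to a unit. So $\Delta(1)+\Delta(\eta)$ does not change.

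Now let $v\notin\Sigma$, $v\nmid p$, be a prime of $F$. The local cohomology at $v$ modulo its unramified part has length $\mathrm{ord}\,L_v(1,\mathrm{Ad}f\otimes\chi)^{-1}$. Adding $v$ to $\Sigma$ therefore cannot increase either $\Delta(\chi)$. Since their sum is constant, both are constant. ∎

Let $\rho_{\mathbb T}$ be the deformation of $\bar\rho$ carried by $\mathbb T$. The base change map $\mathbf T_E\to\mathbb T$ sends $T_v$ to $\mathrm{tr}\,\rho_{\mathbb T}(\mathrm{Frob}_v)$ and $U_v$ to $0$.

**Lemma 2.5.** *The base change map is surjective.*

*Proof.* Let $A$ be its image. As $\bar\rho|_{G_E}$ is absolutely irreducible, Carayol's lemma allows us to assume that $\rho_{\mathbb T}(G_E)$ spans $M_2(A)$. For $s\in G_F$, the matrix $\rho_{\mathbb T}(s)$ normalises $M_2(A)$. So it equals $uh$ with $u\in\mathbb T^\times$ and $h\in\mathrm{GL}_2(A)$. Taking determinants gives $u^2\in A^\times$, and Hensel's lemma gives $u\in A$. Thus $A$ contains all traces. ∎

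**Lemma 2.6.** *If $a>0$ and $\Sigma$ is admissible, then some $g\in\mathcal P$ is supercuspidal at two primes split in $E$.*

*Proof.* At either prime $v$ in the definition of admissibility we have $q_v\equiv-1\pmod p$. Choose a residually trivial character $\xi$ of the unramified quadratic extension of $F_v$, of order $p$ on inertia. Then $\mathrm{Ind}\,\xi$ is irreducible and lifts $\bar\rho|_{G_{F_v}}$. After an unramified twist congruent to $1$, its determinant is cyclotomic.

Under (H), the results of [Gee, §3.1] give a weight two modular lift with cyclotomic determinant and any prescribed locally realisable inertial types away from $p$, lying above $p$ on the same Barsotti–Tate components as $\rho_f$. Prescribe the types just constructed at the two primes, and those of $f$ elsewhere. ∎

## 3. Hirzebruch–Zagier cycles and adjoint $L$-values

In Sections 3 and 4, both $a$ and $b$ are even.

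### 3.1. The cycles

Put $H=\mathrm PB^\times$ and $G=\mathrm P(B\otimes E)^\times$. Identify $B_v$ with $M_2(F_v)$ for $v\notin R$, and write $\eta(h)$ for $\eta(\mathrm{Nrd}\,h)$. With $\mathcal U_\infty$ a maximal compact subgroup, set

$$Y=G(E)\backslash G(\mathbb A_E)/\mathcal U_E\,\mathcal U_\infty.$$

Its components are quotients of a product of $b$ hyperbolic $3$-spaces. For $b=0$ it is a finite set, and integrals over it are sums weighted as in §2.3.

Let $\mathcal H$ be $H^b(Y,\mathcal O)_{\mathfrak m}$ modulo torsion. Non-cuspidal eigensystems are sums of two characters, so $\mathcal H\otimes\mathbb C$ is cuspidal. Each $g\in\mathcal P$ contributes one line to it, through the Jacquet–Langlands transfer $\Pi_g$ of $g_E$.

For $v\in\Sigma$, choose $x_v\in E\otimes F_v$ as in Lemma 2.1(3) for the character $\eta_v$. Put $u=(n(x_v))_{v\in\Sigma}$. Choose a level $\mathcal U_H\subset u\,\mathcal U_Eu^{-1}$ which is hyperspecial outside $\Sigma$, pro-$q_v$ at $v\in\Sigma$, and killed by $\eta$.

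The quaternionic Shimura variety of level $\mathcal U_H$ has real dimension $2b$, and maps properly to $Y$ by $h\mapsto hu$. Weighting its components by the finite part of $\eta$ gives a Borel–Moore cycle $Z$ with coefficients in $\mathcal O$. The sign characters $\eta_\infty$ account for the orientation. We let $z\in\mathcal H$ be the image of the Poincaré dual of $\mathsf wZ$.

**Lemma 3.1.** *The action of $\mathbf T_E$ on $z$ factors through $\mathbb T$. If $\omega$ spans the line of $g\in\mathcal P$, then up to a unit*

$$t_gz=c(g)\,\frac{Z(*\omega)}{\|\omega\|^2}\,\omega.\tag{3.1}$$

*Proof.* Suppose that $z$ has a non-zero component in a cuspidal representation $\Pi$. Then $\Pi$ has a non-zero $(H,\eta)$-period. At a prime split in $E$, its two components are therefore dual, hence isomorphic. Unramified components at inert primes are always Galois invariant. By strong multiplicity one and cyclic descent, $\Pi$ corresponds to the base change of a form $g$ over $F$.

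The form $g$ has weight two and is unramified outside $\Sigma$. After twisting by $\eta$ if necessary, $\bar\rho_g\simeq\bar\rho$. Its central character is $1$ or $\eta$ and is trivial modulo $\varpi$, so it is trivial. Thus $g\in\mathcal P$, and the first assertion follows from §2.3 and Lemma 2.5.

For (3.1), pair $z$ with $\mathsf w(*\omega)$. The adjoint of $U_v$ is $\mathsf wU_v\mathsf w$, so this pairing isolates the line of $\omega$. Now apply Lemma 2.1(2). ∎

### 3.2. The complex places

Use coordinates $(x+iy,t)$ on hyperbolic $3$-space, so that the cycle is the plane $y=0$. After rescaling, the additive character is $e^{4\pi iy}$. Put $s=4\pi t$. The function $sK_1(s)e^{4\pi iy}$ is harmonic, and the Whittaker $1$-form of weight two is

$$\omega_v=d\big(sK_1(s)e^{4\pi iy}\big).$$

Since $(sK_1)'=-sK_0$, its squared length is $s^4(K_0^2+K_1^2)$. Its component normal to the plane is $is^2K_1(s)$. We have

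$$\int_0^\infty s^3(K_0^2+K_1^2)\,ds=1,\qquad\int_0^\infty sK_1\,ds=\frac\pi2,\qquad\lim_{s\to0}sK_1(s)=1.$$

To pass from Haar measures to hyperbolic measures, we divide the local integrals by the constants of §2.1. Integration over $\mathbb C^\times$ contributes an angular factor $\doteq\pi$. The resulting local factors are, up to units,

$$\pi^{-1}\ \text{ for }\|\omega\|^2,\qquad 1\ \text{ for }Z(*\omega),\qquad 1\ \text{ for the vertical geodesic}.\tag{3.2}$$

### 3.3. The period formula

**Proposition 3.2.** *Let $\omega$ span the line of $g\in\mathcal P$. Suppose that $a=0$, or that $g$ is supercuspidal at two primes $v_1,v_2$ split in $E$. Then*

$$Z(*\omega)^2\doteq\pi^b\,r(g)\,\|\omega\|^2.$$

*Proof.* Put $G'=\mathrm{PGL}_{2,E}$ and $H'=\mathrm{PGL}_{2,F}$, and let $\Pi'$ be the representation of $g_E$. Write $P(\phi)$ for the integral of $\phi\,\eta$ over $[H']$ or $[H]$, and $\langle\ ,\ \rangle$ for the bilinear Petersson product.

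*Step 1: the split group.* The Asai $L$-function of $\Pi'$ twisted by $\eta$ is $\zeta_F(s)L(s,\mathrm{Ad}\,g\otimes\eta)$. Let $S$ be a large finite set of places, outside which the vectors are normalised spherical. The residues of the Asai and Rankin–Selberg integrals ([Fl], [Zh, §3]) give, up to fixed powers of $2$,

$$P(\phi)=\frac{L^S(1,\mathrm{Ad}\,g\otimes\eta)}{\zeta_F^S(2)}\prod_{v\in S}\lambda_v(W_v),\qquad
\langle\phi,\phi'\rangle=\frac{L^S(1,\mathrm{Ad}\,g_E)}{\zeta_E^S(2)}\prod_{v\in S}\beta_v(W_v,W_v').\tag{3.3}$$

Here $\lambda_v(W)=\int_{F_v^\times}W(t)\eta_v(t)\,dt/|t|$.

We claim that for pure tensors in $\Pi_g$,

$$\frac{P(\phi)P(\phi')}{\langle\phi,\phi'\rangle}\doteq\frac{\zeta_E^S(2)}{\zeta_F^S(2)^2}\,\frac{L^S(1,\mathrm{Ad}\,g\otimes\eta)}{L^S(1,\mathrm{Ad}\,g)}\prod_{v\in S\setminus R}\frac{\lambda_v(W_v)\lambda_v(W'_v)}{\beta_v(W_v,W'_v)},\tag{3.4}$$

with a unit independent of the vectors. For $a=0$ this is (3.3). In Steps 2 to 4 we assume $a>0$.

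*Step 2: test functions.* At a place $v$ split in $E$, let $\tilde h_v$ be the push-forward of a test function $h_v$ under $(g_1,g_2)\mapsto g_1g_2^{-1}$. Choose test functions $h$ on $G(\mathbb A_E)$ and $h'$ on $G'(\mathbb A_E)$, equal outside $R$, as follows.

* At $v\in R$, the function $h_v$ is the constant of integral $1$, and $\tilde h'_v$ is a pseudo-coefficient of the weight two discrete series.
* At $v_1$, take a matrix coefficient of $\Pi'_{v_1}$ such that $\tilde h_{v_1}$ has non-zero trace on the local component of $g$.
* At $v_2$, take a function supported where $g_1g_2^{-1}$ is regular elliptic with non-zero trace, again such that $\tilde h_{v_2}$ has non-zero trace on the local component of $g$. This is possible because a supercuspidal character does not vanish identically on the elliptic set.

Let $I(h)$ be the integral of the automorphic kernel of $h$ over $[H]\times[H]$ against $\eta\otimes\eta$. Define $I(h')$ in the same way. We show that $I(h)=I(h')$.

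*Step 3: the geometric side.* Let $\dagger$ be the main involution, and let a bar denote Galois conjugation. For $\gamma\in(B\otimes E)^\times$ write

$$\gamma\bar\gamma^\dagger=t(\gamma)+\theta y(\gamma),\qquad t(\gamma)\in F,\quad y(\gamma)\in B,\quad \mathrm{Trd}\,y(\gamma)=0.$$

By Hilbert's Theorem 90, this identifies $G(E)/H(F)$ with the set of $F$-lines spanned by those elements $t+\theta y$ whose reduced norm lies in $N_{E/F}E^\times$. Under this identification $H(F)$ acts by conjugation.

The support condition at $v_2$ forces $t\ne0$, and forces $F(y)$ to be a quadratic field. By Skolem–Noether, such a double coset is determined by $\kappa=\mathrm{Nrd}(y/t)$, and its stabiliser is the anisotropic torus $F(y)^\times/F^\times$. The values which occur are those for which $1+\theta^2\kappa\in N_{E/F}E^\times$ and $F(\sqrt{-\kappa})$ embeds in $B$. The same description holds locally, and for $G'$.

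So the relevant double cosets of $G$ correspond to those of $G'$ which are elliptic at every place of $R$, and corresponding cosets have isomorphic stabilisers. At $v\in R$, the orbital integral of $\tilde h_v$ is the inverse of the volume of the torus. That of $\tilde h'_v$ is its negative on elliptic elements, and zero on hyperbolic elements. The signs cancel because $a$ is even.

At $v\notin R$, corresponding elements lie in the same local double coset. The function $\gamma\mapsto\eta_v(t(\gamma))$ transforms by $\eta_v\otimes\eta_v$ under $H(F_v)\times H(F_v)$. The two twisted orbital integrals therefore agree once each is multiplied by this function. For rational $\gamma$, the product of these factors over $v\notin R$ is $1$. Hence $I(h)=I(h')$.

*Step 4: the spectral side.* The choice at $v_1$ makes both kernels cuspidal. Thus $I(h)=\sum_\Pi J_\Pi(h)$, absolutely convergently, where

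$$J_\Pi(h)=\sum_iP(\Pi(h)\phi_i)\,P(\phi_i^\vee)$$

for dual bases. Varying the spherical components and using strong multiplicity one, we get $J_{\Pi_g}(h)=J_{\Pi'}(h')$.

At a split place the invariant functional is unique up to a scalar. So each side depends on the test function at $v_1$, $v_2$ and $R$ only through the trace of its push-forward on the relevant local component of $g$. These traces are non-zero at $v_1,v_2$ and equal to $1$ at $R$. The identity therefore holds for every test function outside $R$. Evaluating $J_{\Pi'}$ by (3.3) gives (3.4).

*Step 5: the local factors.* To obtain $Z(*\omega)$ and $\|\omega\|^2$, divide $P$ and $\langle\ ,\ \rangle$ by the volumes of the respective levels. The zeta values in (3.4) cancel. At $v\in R$, the volume of $G(E\otimes F_v)$ is the square of that of $H(F_v)$, so these places contribute units. The places of $\Sigma$ contribute units by Lemma 2.1(2) and (3). Each complex place contributes $\pi$ by (3.2). ∎

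## 4. Toric cycles modulo $p$

### 4.1. An auxiliary CM field

By Chebotarev's theorem for a ray class field, there is a totally positive $\lambda\in\mathcal O_F$ with the following two properties.

* The element $-\lambda$ is a square and a unit at $\Sigma$ and above $6p$.
* The ideal $\mathfrak l=(\lambda)$ is prime, and $F_{\mathfrak l}=\mathbb Q_\ell$.

Then $\ell\ge5$ and $\ell\ne p$. The CM field $K=F(\sqrt{-\lambda})$ is split at $\Sigma$ and above $p$, and $\mathfrak l$ is the only finite prime which ramifies in it. Let $\varepsilon$ be its quadratic character.

The Hilbert symbol $(\theta^2,-\lambda)_v$ is trivial at every finite $v\neq\mathfrak l$, and its product over the real places is $(-1)^b=1$. It is therefore trivial at $\mathfrak l$, which means that **$\mathfrak l$ splits in $E$**.

Put

$$\mathcal G=K^\times\backslash\mathbb A_{K,f}^\times\Big/\mathbb A_{F,f}^\times\prod_{v\ne\mathfrak l}\mathcal O_{K,v}^\times.$$

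Let $A_n\subset\mathcal G$ be the image of the units of $\mathbb Z_\ell[\ell^n\sqrt{-\lambda}]$. Then $A_0\simeq\mathbb Z_\ell$ has finite index, and $A_n=A_0^{\ell^n}$. So the torsion subgroup $\mathcal G_0$ is finite and $\mathcal G/\mathcal G_0\simeq\mathbb Z_\ell$. A character has conductor $n$ if it is trivial on $A_n$ but not on $A_{n-1}$.

**Lemma 4.1.** *An element of $\mathcal G_0$ represented by an idele whose $\mathfrak l$-component lies in $K^\times F_{\mathfrak l}^\times$ is trivial.*

*Proof.* We may take the $\mathfrak l$-component to be $1$. A power of the idele is the product of some $\alpha\in K^\times$, an idele of $F$, and units away from $\mathfrak l$. Its $\mathfrak l$-component shows that $\alpha\in F$. So the ideal defined by our idele is invariant under conjugation. It is prime to $\mathfrak l$, and $K/F$ is unramified elsewhere, so this ideal comes from $F$. ∎

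### 4.2. The cycles and their periods

We apply one construction to two tori: that of $K/F$ in $\mathrm PD^\times$, and that of $KE/E$ in $G$. Let $M$ be the base field and $T$ the torus. Let $\mu$ be a finite order character of $[T]$ which is trivial at infinity, has conductor $n$ at each prime above $\mathfrak l$, and is otherwise unramified outside $\Sigma$.

After conjugation by an adelic element, we may assume the following.

* At $\Sigma$ and at the complex places, $T$ is the diagonal torus.
* Above $\mathfrak l$, the element $\sqrt{-\lambda}$ acts as $\left(\begin{smallmatrix}0&1\\-\lambda&0\end{smallmatrix}\right)$.
* At the other primes, the maximal compact subgroup of $T$ lies in $\mathrm{PGL}_2(\mathcal O_v)$.

Let $y_n$ be $\mathrm{diag}(\ell^n,1)$ at each prime above $\mathfrak l$. Let $u_\mu=(n(x_v))_{v\in\Sigma}$ be as in Lemma 2.1(3) for $\mu$. Give $T$ the level which is a sufficiently small pro-$q_v$ group at $v\in\Sigma$, the unit group of conductor $n$ above $\mathfrak l$, and maximal compact elsewhere.

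The map $t\mapsto t\,u_\mu y_n$, weighted by $\mu$, defines a compact cycle $C_\mu$ with coefficients in $\overline{\mathbb Z}_p$. Its dimension is $0$ over $F$ and $b$ over $E$. It does not depend on a choice of eigenform.

For pure tensors in a cuspidal representation $\Pi$, Waldspurger's formula ([Wa], [YZZ, Theorem 1.4]) reads, up to a power of $2$,

$$\frac{\int_{[T]}\phi\mu\cdot\int_{[T]}\phi'\mu^{-1}}{\langle\phi,\phi'\rangle}
=\frac{\zeta_M^S(2)\,L^S(\frac12,\Pi\times\mu)}{L^S(1,\varepsilon_M)^2\,L^S(1,\mathrm{Ad}\,\Pi)}\prod_{v\in S}\int_{T(M_v)}\frac{\langle t\phi_v,\phi'_v\rangle}{\langle\phi_v,\phi'_v\rangle}\,\mu(t)\,dt,$$

where $\varepsilon_M$ is the character of $KM/M$.

Take $S=\Sigma\cup\{\mathfrak l\}\cup\{v\mid\infty\}$, and divide by the volumes of the levels. The factors $\zeta_M^S(2)$ and $L^S(1,\varepsilon_M)$ cancel.

Where $T$ is split, the integral of $\beta_v(tW,W')\mu(t)$ is, up to sign, the product of the Mellin transforms of $W$ and $W'$. So the places of $\Sigma$ contribute units by Lemma 2.1, and a complex place contributes $\pi$ by (3.2). A real place contributes the volume of the compact group divided by that of the torus, which is also $\doteq\pi$.

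Let $e_M$ be the number of archimedean places of $M$. For a depleted eigenclass $\omega$ in $\Pi$ we obtain

$$\frac{C_\mu(\omega)\,C_{\mu^{-1}}(\omega)}{\|\omega\|^2}\doteq\pi^{e_M}\,\frac{L^S(\frac12,\Pi\times\mu)}{L^S(1,\mathrm{Ad}\,\Pi)}\prod_{v\mid\mathfrak l}k_v.\tag{4.1}$$

The factor $k_v$ depends only on the local data at $v$, and we shall not need its value.

### 4.3. Non-vanishing modulo $p$

We use the following case of [CV, Corollary 2.10].

**Theorem 4.2** (Cornut–Vatsal). *Let $\mathcal U\subset D_f^\times$ be open compact, and put $X=D^\times\backslash D_f^\times/\mathcal U$. Let $t_1,\dots,t_m\in\mathbb A_{K,f}^\times$ be such that no ratio $t_i/t_j$ with $i\ne j$ has its $\mathfrak l$-component in $K^\times F_{\mathfrak l}^\times$. Then the following holds for all large $n$. Any tuple in $X^m$ whose reduced norms agree in $F_+^\times\backslash\mathbb A_{F,f}^\times/\mathrm{Nrd}\,\mathcal U$ with those of $(\alpha_0t_iy_n)_i$, for some $\alpha_0\in\mathbb A_{K,f}^\times$, equals $(\alpha t_iy_n)_i$ for some $\alpha\in\mathbb A_{K,f}^\times$.*

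Write $\eta_K=\eta\circ N_{K/F}$.

**Proposition 4.3.** *Let $g\in\mathcal P$. For all but finitely many finite order characters $\nu$ of $\mathcal G/\mathcal G_0$, both $C_\nu(\varphi_g)$ and $C_{\nu\eta_K}(\varphi_g)$ are units.*

*Proof.* Let $\chi\in\{1,\eta\}$, and let $u$ be the translating element for $\chi\circ N_{K/F}$. Set

$$\Phi(x)=\sum_t\chi(\mathrm{Nrd}(xt))\,\varphi_g(xtu)\bmod\varpi,$$

where $t$ runs over the maximal compact subgroup of $T$ at $\Sigma$, modulo the chosen level. If $\nu$ has conductor $n$, the period in question reduces to

$$\sum_{t\in\mathcal G/A_n}\nu(t)\,\Phi(ty_n).\tag{4.2}$$

We first check that $\Phi\ne0$. Before the twist by $\chi\circ\mathrm{Nrd}$, the sum defining $\Phi$ has Kirillov function $\chi_vW^\circ$ at $v\in\Sigma$, up to a unit Gauss sum. By finite Fourier inversion, $W^\circ$ is a $\overline{\mathbb Z}_p$-linear combination of unipotent translates of this function. Since $\varphi_g$ is primitive, $\Phi\ne0$.

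Let $k$ be a finite field containing the values of $\Phi$ and the $\ell$-th roots of unity. Let $\ell^s$ be the number of $\ell$-power roots of unity in $k$. Any other $\ell$-power root of unity has trace zero to $k$, and $[k(\nu):k]$ is a power of $\ell$.

Suppose that (4.2) vanishes, with $n\geq 2s$. Multiply it by $\nu(\alpha)^{-1}$ and take the trace to $k$. Only the terms with $t\in\alpha\,\mathcal G_0A_{n-s}$ survive. The elements $1+j\ell^{n-s}\sqrt{-\lambda}$ identify $A_{n-s}/A_n$ with $\mathbb Z/\ell^s$, and

$$y_n^{-1}\big(1+j\ell^{n-s}\sqrt{-\lambda}\big)y_n\in n(j\ell^{-s})\,\mathrm{GL}_2(\mathbb Z_\ell).$$

Hence there is a primitive $\ell^s$-th root of unity $\zeta$ such that

$$\sum_{t\in\mathcal G_0}\Psi_\zeta(\alpha ty_n)=0\quad\text{for all }\alpha,\qquad\text{where }\ \Psi_\zeta(x)=\sum_{j\bmod\ell^s}\zeta^j\,\Phi\big(x\,n(j\ell^{-s})\big).\tag{4.3}$$

There are finitely many functions $\Psi_\zeta$, and they do not depend on $n$.

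None of them is zero. Indeed, right translation by $\mathrm{diag}(\mathbb Z_\ell^\times,1)$ permutes them transitively. If they all vanished, then $\Phi$ would be fixed by $n(\ell^{-1})$, contrary to Lemma 2.3.

Moreover, $\Psi_\zeta$ is non-zero on each of the two sets where $\varepsilon\circ\mathrm{Nrd}=\pm1$. Since $\bar\rho$ is not induced from $K$, there is a good prime $v$ inert in $K$ at which the $T_v$-eigenvalue of $\Psi_\zeta$ is non-zero, and $T_v$ exchanges the two sets.

We can therefore choose $x$ with $\Psi_\zeta(x)\ne0$ and $\mathrm{Nrd}\,x\in F_+^\times\,\mathrm{Nrd}(\alpha_0y_n)$ for some $\alpha_0$. The point $x'=x\,n(\ell^{-s})$ has the same reduced norm, and

$$\Psi_\zeta(x')=\zeta^{-1}\Psi_\zeta(x)\ne\Psi_\zeta(x).$$

By Lemma 4.1, Theorem 4.2 applies to representatives of $\mathcal G_0$. For large $n$ it gives two tuples $(\alpha ty_n)_{t\in\mathcal G_0}$ which agree at every $t\neq1$, and have entries $x$ and $x'$ at $t=1$. They cannot both satisfy (4.3). So $n$ is bounded. ∎

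We now transport this information to $E$. For $\nu$ as above, let $C$ and $C'$ be the cycles on $Y$ attached to $\nu\circ N_{KE/K}$ and to its inverse.

**Corollary 4.4.** *There is a character $\nu$ such that, for every $g\in\mathcal P$ and every $\omega$ spanning its line in $\mathcal H\otimes\mathbb C$,*

$$C(\omega)\,C'(\omega)\doteq\frac{\|\omega\|^2}{\pi^b\,c(g)^2\,r(g)}.\tag{4.4}$$

*Proof.* Choose $\nu$ so that Proposition 4.3 applies to $\nu$ and $\nu^{-1}$ for all $g\in\mathcal P$. Since $\mathfrak l$ splits in $E$, the characters $\nu$ and $\nu\eta_K$ have the same local factor $k=k_{\mathfrak l}$. It is also the factor of $\nu\circ N_{KE/K}$ at each of the two primes above $\mathfrak l$.

By (2.1) and (4.1) over $F$, for $\mu=\nu$ and for $\mu=\nu\eta_K$ we have

$$c(g)^{-1}\doteq\pi^d\,k\,\frac{L^S(\frac12,g\times\mu)}{L^S(1,\mathrm{Ad}\,g)}.$$

On the other hand,

$$L^S(\tfrac12,g_E\times\nu\circ N_{KE/K})=L^S(\tfrac12,g\times\nu)\,L^S(\tfrac12,g\times\nu\eta_K),$$

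and $L^S(1,\mathrm{Ad}\,g_E)=r(g)\,L^S(1,\mathrm{Ad}\,g)^2$, again because $\mathfrak l$ splits in $E$. Substitute these into (4.1) over $E$, where $e_E=2d-b$. ∎

## 5. Congruences, periods and Selmer groups

### 5.1. Proof of Theorem 1.2

Take $g=f$ if $a=0$. Otherwise take $g$ as in Lemma 2.6. By (3.1) and Proposition 3.2,

$$\|t_gz\|^2\doteq c(g)^2\,\frac{Z(*\omega)^2}{\|\omega\|^2}\doteq\pi^b\,c(g)^2\,r(g).$$

Then (4.4) gives $C(t_gz)\,C'(t_gz)\doteq1$. Each factor is the value of an integral class on an integral cycle, so each is a unit. In particular $t_gz\notin\varpi\mathcal H$.

For every $g'\in\mathcal P$, the element $t_{g'}$ is non-zero in $\mathbb T/\varpi$ and is killed there by the maximal ideal. By Theorem 2.2 the ring $\mathbb T/\varpi$ is Gorenstein, so its socle is a line. Every $t_{g'}$ therefore spans this socle.

The map $\mathbb T/\varpi\to\mathcal H/\varpi$, $t\mapsto tz$, is non-zero on the socle, hence injective. So $\mathbb Tz$ is free over $\mathbb T$ and saturated in $\mathcal H$. The proof of Lemma 3.1 shows that the base changes occurring in $\mathcal H\otimes\mathbb C$ are exactly the lines indexed by $\mathcal P$. Comparing ranks proves (1).

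The element $t_f$ is congruent modulo $\varpi\mathbb T$ to a unit multiple of $t_g$. The cycles $C$ and $C'$ are the same for $f$ and for $g$, so $C(t_fz)$ and $C'(t_fz)$ are units. By (1), $\delta=t_fz$ generates the $f_E$-line of $\mathcal H$. Formula (4.4), applied to $f$ and $\delta$, proves (2). ∎

### 5.2. Proof of Theorem 1.1

We must show that $\Delta(\eta)=\Delta(1)$. By Lemma 2.4 we may enlarge $\Sigma$.

Suppose first that $d$ is even, and take $\Sigma$ admissible. Here $b=0$, and $\mathcal H$ is the module of Theorem 2.2 for the field $E$. By (2.1) over $E$ and Theorem 1.2(2),

$$c(f_E)\doteq c(f)^2\,r(f).\tag{5.1}$$

By Theorem 2.2, $\mathrm{ord}\,c(f)$ is the length of $\mathrm{Sel}_\Sigma(1)$, and $\mathrm{ord}\,c(f_E)$ is the length of $\mathrm{Sel}_\Sigma(1)\oplus\mathrm{Sel}_\Sigma(\eta)$. So (5.1) is the assertion.

Now let $d$ be odd. Choose a totally real quadratic extension $F'\ne E$ of $F$ in which $p$ is unramified, with character $\eta'$, and add its ramified primes to $\Sigma$. Let $F''$ be the field of $\eta\eta'$. Both $F'$ and $F''$ have even degree, and (H) persists over them. The case already proved, applied to $EF'/F'$ and to $EF'/F''$, gives

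$$\Delta(\eta)+\Delta(\eta\eta')=\Delta(1)+\Delta(\eta'),\qquad \Delta(\eta)+\Delta(\eta')=\Delta(1)+\Delta(\eta\eta').$$

Adding the two equations gives $\Delta(\eta)=\Delta(1)$. ∎

### 5.3. Proof of Corollary 1.3

If $E$ is totally real, Theorems 1.1 and 2.2 give (5.1) for every $\Sigma$. Both formulas in (1) restate it.

If $E$ is CM, then $a=0$ and $G=\mathrm{PGL}_{2,E}$. Normalise $\omega$ so that its Whittaker function is depleted at $\Sigma$, normalised spherical at the other primes, and given by §3.2 at infinity. The periods are defined by requiring that $\omega/\Omega_1$ and $*\omega/\Omega_2$ generate the $f_E$-lines of $H^d(Y,\mathcal O)_{\mathfrak m}$ and $H_c^{2d}(Y,\mathcal O)_{\mathfrak m}$ modulo torsion.

The congruence number $c(f_E)$ measures the index of the $f_E$-line of $\mathcal H$ in the $f_E$-projection of $\mathcal H$. Poincaré duality twisted by $\mathsf w$, together with Lemma 2.1(2), gives

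$$c(f_E)\doteq\frac{\|\omega\|^2}{\Omega_1\Omega_2}.$$

By (3.2), (3.3) and Lemma 2.1(2),

$$\|\omega\|^2\doteq\pi^{-d}\,L^\Sigma(1,\mathrm{Ad}f)\,L^\Sigma(1,\mathrm{Ad}f\otimes\eta).$$

Theorem 1.2(2) says that $\|\omega\|^2/\Omega_1^2\doteq\pi^dc(f)^2r(f)$. Hence $\Omega_1\doteq\Omega(f)$. Substituting this into the formula for $c(f_E)$ gives the last assertion. ∎

## References

[CNR] A. Cauchi, M.-H. Nicole, G. Rosso, *Hirzebruch–Zagier cycles in $p$-adic families and adjoint $L$-values*, arXiv:2411.02984.

[CV] C. Cornut, V. Vatsal, *CM points and quaternion algebras*, Doc. Math. 10 (2005), 263–309.

[DFG] F. Diamond, M. Flach, L. Guo, *The Tamagawa number conjecture of adjoint motives of modular forms*, Ann. Sci. École Norm. Sup. 37 (2004).

[DHI] K. Doi, H. Hida, H. Ishii, *Discriminant of Hecke fields and twisted adjoint $L$-values for GL(2)*, Invent. Math. 134 (1998).

[Dim] M. Dimitrov, *On Ihara's lemma for Hilbert modular varieties*, Compos. Math. 145 (2009).

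[Fl] Y. Flicker, *Twisted tensors and Euler products*, Bull. Soc. Math. France 116 (1988).

[Fu] K. Fujiwara, *Deformation rings and Hecke algebras in the totally real case*, arXiv:math/0602606.

[Gee] T. Gee, *Automorphic lifts of prescribed types*, Math. Ann. 350 (2011).

[Hi] H. Hida, *Non-critical values of adjoint $L$-functions for SL(2)*, Proc. Sympos. Pure Math. 66, Part 1 (1999).

[JL] H. Jacquet, K. F. Lai, *A relative trace formula*, Compositio Math. 54 (1985).

[LX] Q. Lv, B. Xie, *Comparison of canonical periods under base change*, arXiv:2512.08599.

[Ri] T. Ricoul, *A divisibility of automorphic periods for the real quadratic base change of $\mathrm{GL}_3$*, arXiv:2609.26477.

[TU] J. Tilouine, E. Urban, *Integral period relations and congruences*, Algebra Number Theory 16 (2022).

[Va] V. Vatsal, *Special values of anticyclotomic $L$-functions*, Duke Math. J. 116 (2003).

[Wa] J.-L. Waldspurger, *Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de symétrie*, Compositio Math. 54 (1985).

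[YZZ] X. Yuan, S.-W. Zhang, W. Zhang, *The Gross–Zagier formula on Shimura curves*, Ann. of Math. Stud. 184 (2013).

[Zh] W. Zhang, *Automorphic period and the central value of Rankin–Selberg $L$-function*, J. Amer. Math. Soc. 27 (2014).
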